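\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{bootstrap*}{Bootstrap Step}
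\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Instability below the lift-up threshold]{Instability of the three-dimensional Couette flow below the lift-up threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 3d Navier--Stokes equations on $\T\times\R\times\T$ near the Couette flow, at small viscosity $\nu$. The linearized equations amplify the $L^2$ norm of the velocity by a factor of at most $C\nu^{-1}$, and Wei and Zhang proved that perturbations of size $o(\nu)$ in $H^2$ stay small. In 1993, Trefethen, Trefethen, Reddy and Driscoll conjectured that nonlinear feedback pushes the transition threshold of shear flows below $\nu$ by a power of $\nu$. We prove that the stability threshold in the energy norm has this property: for some $\sigma>0$ there are smooth perturbations of size $O(\nu^{1+\sigma})$ in $L^2$ that grow to a size independent of $\nu$.

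The data consist of oblique waves concentrated in thin layers. Our first result shows that an echo lets them pass twice through the Orr mechanism, after which they leave behind large-scale streamwise rolls of size $\nu$. Our second result follows the solution up to the viscous time scale, on which these rolls create a streak of order one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Couette flow $U^S=(y,0,0)$ is a stationary solution of the three-dimensional Navier--Stokes equations
\begin{equation}\label{eq:NS}
\de_tU+(U\cdot\nabla)U+\nabla p-\nu\Delta U=0,\qquad \nabla\cdot U=0,
\end{equation}
for $(x,y,z)\in\T\times\R\times\T$. Here $\T=\R/2\pi\Z$, and $\nu>0$ is the inverse Reynolds number. A perturbation $u=U-U^S=(u^x,u^y,u^z)$ obeys
\begin{equation}\label{eq:pert}
\begin{cases}
\de_tu+y\de_xu+u^ye_x+\nabla p-\nu\Delta u=-(u\cdot\nabla)u,\\
\nabla\cdot u=0,\qquad u(0)=u^{in}.
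\end{cases}
\end{equation}

Kelvin \cite{Kelvin} suggested that a linearly stable shear flow withstands only disturbances whose size shrinks as $\nu\to0$. Many theorems now give powers of $\nu$ that suffice for stability. In proving one for the two-dimensional Poiseuille flow, Coti Zelati, Elgindi and Widmayer \cite{CEW} pointed out that the exponent may vary with the norm, and that the norms in use have no evident physical basis. This paper concerns the norm most used in the physics literature, the kinetic energy, and three dimensions, where transition is observed. We work with the Couette flow, which is the local model of plane and pipe Poiseuille flow away from the centreline.

The natural benchmark comes from the linearization of \eqref{eq:pert}, whose solutions satisfy
\begin{equation}\label{eq:linbound}
\sup_{t\ge0}\|u_{\rm lin}(t)\|_{L^2}\le C\nu^{-1}\|u^{in}\|_{L^2}.
\end{equation}
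The bound is attained by the \emph{lift-up effect} \cite{EP}. An $x$-independent field $(u^y,u^z)$, called a \emph{roll}, survives for a time $\nu^{-1}$ and meanwhile drives a \emph{streak} $u^x\approx-tu^y$. So data of size $\nu$ can grow to order one, and no linear mechanism does better.

We show that a nonlinear mechanism does better, in two steps. Section \ref{sec:echo} produces rolls of size $\nu$ from much smaller data. Section \ref{sec:streak} shows that these rolls go on to create a streak of order one.

\subsection{Nonlinear amplification by an echo}
Throughout the paper we fix $\sigma=1/1300$. Our first result describes the solution on a time interval much shorter than $\nu^{-1}$.

\begin{theorem}\label{thm:rolls}
There is a divergence-free field $V_*=(V_*^y,V_*^z)\in H^\infty(\R\times\T)$, with $V_*^y\neq0$, for which the following holds. For all small $\nu>0$ there are a time $T_1\le\nu^{-1/2}$ and a divergence-free Schwartz datum with
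\begin{equation}\label{eq:datasize}
\|u^{in}\|_{H^s}\le C_s\,\nu^{1+\sigma-s/3},\qquad s\ge0,
\end{equation}
such that the solution of \eqref{eq:pert} is smooth on $[0,T_1]$ and
\begin{equation}\label{eq:decomp}
u(T_1)=(S_0,\nu V_0)+f_0.
\end{equation}
The scalar $S_0$ and the divergence-free field $V_0$ depend only on $(y,z)$, and for every $j\ge0$
\begin{equation}\label{eq:conv}
\|V_0-V_*\|_{H^j}+\|S_0\|_{H^j}+\nu^{-j}\|f_0\|_{H^j}\to0\qquad\text{as }\nu\to0.
\end{equation}
\end{theorem}

Here is the mechanism. Let $T=\nu^{-1/3}$ be the time scale of enhanced dissipation, and let $K\approx\nu^{-\sigma}$. A wave that leans against the shear with vertical frequency $T$ gains a factor $T$ when it is turned upright. This is the Orr mechanism \cite{Orr}. A two-dimensional wave loses the gain immediately, but an oblique wave keeps it in its horizontal velocity for a time of order $T$.

We start two oblique packets $A$ and $B$ with amplitude $K\nu$, so that they reach the amplitude $K\nu^{2/3}$. Their product forces a third packet $C$ of amplitude $(K\nu^{2/3})^2T=K^2\nu$. This packet again leans against the shear, and it grows in turn to $K^2\nu^{2/3}$: this is the echo. The Reynolds stress of $C$ then generates rolls of amplitude $K^4\nu$. Finally, we concentrate the packets in evenly spaced layers that fill a fraction $K^{-4}$ of the volume. The data then have $L^2$ norm $\nu/K$, while the large-scale average of the rolls has size $\nu$.

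The difficulty is that each echo multiplies amplitudes by a power of $K$, so that the nonlinearity is not perturbative. We must produce one echo and exclude a cascade of further ones. Two facts make this possible. An echo requires streamwise wavenumbers of opposite signs, and is therefore penalized by a weight $\rho^{|k|}$ with $\rho$ a power of $K$. The single interaction that survives this weight is nilpotent, because of the order in which the waves are turned upright. The resulting estimates are proved in Sections \ref{ssec:waves} and \ref{ssec:struct}, the solution is constructed in Section \ref{ssec:fixed}, and the rolls are computed in Section \ref{ssec:rolls}.

Several ingredients have a history. Echoes in two-dimensional shear flows were studied in \cite{VMW,DM}. Three-dimensional echoes and the amplitude $\nu^{2/3}$ appear as obstacles to stability in \cite{BGM1,BGM2}. The strong interaction of oblique waves in thin layers is known from formal asymptotics \cite{GC,GL}. The succession of Orr growth, oblique waves and lift-up is seen in computed optimal perturbations \cite{PWK,DMBH}. Analytic norms with a shrinking radius are a standard tool against echoes \cite{MV}, and the use of Dirichlet kernels to concentrate a wave follows \cite{BV}.

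\subsection{The transition threshold in the energy norm}
Our second result is that the solutions above leave a fixed neighbourhood of the Couette flow.

\begin{theorem}\label{thm:main}
There are a nonzero function $S_*\in H^3(\R\times\T)$ and times $t_\nu\le 2\nu^{-1}$ such that the solutions of Theorem \ref{thm:rolls} remain smooth on $[0,t_\nu]$, and $u(t_\nu)\to(S_*,0,0)$ in $H^3$ as $\nu\to0$. In particular, there are $C,c_0>0$ such that for all small $\nu$
\begin{equation}
\|u^{in}\|_{L^2}\le C\nu^{1+\sigma},\qquad \|u(t_\nu)\|_{L^2}\ge c_0.
\end{equation}
\end{theorem}

Call $\gamma$ \emph{admissible} for a norm $X$ if, for every $\delta>0$, there is $c>0$ such that $\|u^{in}\|_X\le c\nu^\gamma$ and $\nu\le c$ imply $\|u(t)\|_{L^2}\le\delta$ for as long as the solution is smooth. The threshold exponent $\gamma(X)$ is the infimum of the admissible $\gamma$; compare \cite{BGMsurvey}. Theorem \ref{thm:main} and \eqref{eq:datasize} give the following.

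\begin{corollary}\label{cor:main}
One has $\gamma(H^s)\ge1+\sigma-s/3$. Hence the threshold exponent is strictly larger than $1$ in $L^2$, and in $H^s$ for $0\le s<3\sigma$.
\end{corollary}

Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD} conjectured an exponent larger than $1$. Their reason was that the nonlinearity might turn the output of linear growth into new input, and the echo above is such a process. The conjecture has been controversial. The feedback in their model was criticized in \cite{Waleffe}, and the formal analysis of Chapman \cite{Chapman} gave the exponent $1$ for the Couette flow. Computations gave larger values, about $5/4$ in \cite{RSBH} and about $1.35$ in \cite{DMBH}.

The rigorous results supported the value $1$. Bedrossian, Germain and Masmoudi obtained it in Gevrey classes \cite{BGM1,BGM2}, along with the bound $3/2$ in high Sobolev spaces \cite{BGM3}. Wei and Zhang \cite{WZ} then proved $\gamma(H^2)=1$; see \cite{CWZ} for the channel. Corollary \ref{cor:main} shows that their theorem fails in the energy norm. On the side of instability, Bian, Grenier, Iooss and Yang \cite{BGIY} recently constructed steady states at $L^2$ distance $\nu^{1/2}$ from the plane Couette flow, and travelling waves at distance $\nu$ from the pipe flow. We know of no earlier proof that a perturbation of the Couette flow of size $o(\nu)$ can reach order one. Thresholds in two dimensions, where there is no lift-up, are studied for instance in \cite{CEW,DZ,Zhang,CJWZ,LMZ}.

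To prove Theorem \ref{thm:main} we need the growing streak to be stable under $x$-dependent perturbations. Since $f_0$ in \eqref{eq:decomp} is smaller than every power of $\nu$, we can afford to lose powers of $\nu$. This allows a short weighted energy estimate (Section \ref{ssec:lin}) in place of the sharp estimates of \cite{WZ}.

\begin{remark}
The value of $\sigma$ is not optimized, and we do not determine $\gamma(L^2)$. Instability here means a departure of order one from the laminar flow; we do not prove that the streak breaks down into turbulence. Our proof uses the explicit linear theory of the Couette flow, and covers neither walls nor the Poiseuille profile.
\end{remark}

\section{Nonlinear amplification by an echo}\label{sec:echo}
In this section we prove Theorem \ref{thm:rolls}, with the parameters
\begin{equation}\label{eq:param}
T=\nu^{-1/3},\quad K=\lceil\nu^{-\sigma}\rceil,\quad P=\frac{T}{K^{12}},\quad M=\frac{2T}{K^8},\quad \rho=K^9,\quad T_1=K^{24}T\log^2T.
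\end{equation}
Since $205\sigma<1/6$, for small $\nu$ we have
\begin{equation}\label{eq:room}
K^{169}T^{3/2}\le\rho^{-4}T^2,\qquad T_1\le T^{3/2}.
\end{equation}

\subsection*{Notation conventions for Section \ref{sec:echo}}
The viscosity is always small. Constants, including those implicit in $\lesssim$, are independent of $\nu$ and of the frequencies. The letter $\LL$ stands for any quantity of the form $C(\log T)^C$, so that $\LL/K\to0$. For a vector $a$ we write $a'=(a^y,a^z)$. Frequencies are denoted by $\zeta=(k,\eta,l)\in\Z\times\R\times\Z$, and $\int\dd\zeta$ includes the sums over $k$ and $l$. In an interaction $\zeta=\zeta_1+\zeta_2$, a subscript $1$ or $2$ means evaluation at $\zeta_1$ or $\zeta_2$.

\subsection{Basic setup}
We expand in waves that move with the shear:
\[
u=\int\hat u(t,\zeta)\,\e^{i\xi\cdot(x,y,z)}\dd\zeta,\qquad \xi=(k,\theta,l),\qquad \theta=\eta-kt.
\]
For $k\ne0$, the \emph{critical time} $t_c=\eta/k$ is the time at which $\theta$ vanishes. Let $\PP_\xi$ be the orthogonal projection onto $\xi^\perp$. Equation \eqref{eq:pert} says that $a=\hat u(\cdot,\zeta)$ solves
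\begin{equation}\label{eq:ode}
\dot a+\nu|\xi|^2a=-a^ye_x+\frac{2ka^y}{|\xi|^2}\,\xi+\PP_\xi n,\qquad \xi\cdot a=0,
\end{equation}
with $n=-i\int(\xi\cdot\hat u(\zeta_1))\,\hat u(\zeta_2)\,\dd\zeta_1$. By incompressibility, $\xi\cdot\hat u(\zeta_1)=\xi_2\cdot\hat u(\zeta_1)$.

Put $\bk=(k,0,l)$ and $r=|\bk|$. If $r\ne0$, the unknowns $q=|\xi|^2a^y$ and $\varpi=la^x-ka^z$ turn \eqref{eq:ode} into
\begin{equation}\label{eq:qw}
\dot q+\nu|\xi|^2q=r^2n^y-\theta\,\bk\cdot n,\qquad
\dot\varpi+\nu|\xi|^2\varpi=-\frac{lq}{|\xi|^2}+ln^x-kn^z,
\end{equation}
and
\begin{equation}\label{eq:recover}
a=\frac{q}{|\xi|^2}\Big(e_y-\frac{\theta}{r^2}\bk\Big)+\frac{\varpi}{r^2}(l,0,-k),\qquad
|a|^2=\frac{|q|^2}{r^2|\xi|^2}+\frac{|\varpi|^2}{r^2}.
\end{equation}

A \emph{Kelvin wave} starting at time $s$ is a solution of \eqref{eq:ode} with $n=0$ for $t\ge s$, extended by zero to $t<s$. It has the form $a(t)=\exp(-\nu\int_s^t|\xi|^2)\,a_0(t)$, where $a_0$ solves the same equation with $\nu=0$. If $k=0$, then $a_0(t)=a(s)-(t-s)a^y(s)e_x$. If $k\ne0$, then \eqref{eq:qw} and \eqref{eq:recover} give
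\begin{equation}\label{eq:inviscid}
|a_0^y(t)|\le\frac{r|\xi(s)|}{|\xi(t)|^2}|a(s)|,\qquad
|a_0(t)|\le\Big(1+\frac{|\xi(s)|}{|\xi(t)|}\Big)|a(s)|+\int_s^t|a_0^y|,
\end{equation}
and enhanced dissipation takes the form
\begin{equation}\label{eq:ED}
\nu\int_s^t\theta^2\ge\frac{(t-s)^3}{12T^3}.
\end{equation}
These formulas imply \eqref{eq:linbound}, because $|\xi(s)|\le(1+t-s)|\xi(t)|$, and $a^y=0$ when $r=0$.

We now define the data. Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi=1$, and set
\begin{equation}\label{eq:phi}
\varphi(\eta)=\frac1{2K^4+1}\sum_{|j|\le K^4}\chi(\eta-jP).
\end{equation}
Then $\varphi\ge0$ is even and supported in $[-M,M]$, with $\|\varphi\|_{L^1}=1$ and $\|\varphi\|_{L^2}\lesssim K^{-2}$. Let $u_A$ and $u_B$ be the real solutions of the linearized equation whose initial values have $\varpi=0$ and
\begin{equation}\label{eq:data}
\begin{aligned}
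u_A:\quad &q=KT^{-2}\varphi(\eta-T)&&\text{for }(k,l)=(1,1)\text{ and }(1,-1),\\
u_B:\quad &q=KT^{-2}\varphi(\eta-4T)&&\text{for }(k,l)=(2,3).
\end{aligned}
\end{equation}
Their only other modes are the complex conjugates of these. The critical times of $u_A$ lie within $M$ of $T$, and those of $u_B$ lie within $M/2$ of $2T$. We take $u^{in}=u_A(0)+u_B(0)$. On its Fourier support $|\xi|$ is comparable to $T$. Hence \eqref{eq:recover} gives $\|u^{in}\|_{H^s}\le C_sT^sKT^{-3}K^{-2}$, which implies \eqref{eq:datasize}.

\subsection{Preliminary estimates for Kelvin waves}\label{ssec:waves}
We use two weights. The first is exponential. Let $\cI=[2T-2M,2T+2M]$, and for $0\le t\le T_1$ set
\begin{gather*}
\kappa=1+|k|+|l|+\frac{|\eta|}{T},\qquad d=\operatorname{dist}(\eta,P\Z),\qquad
\lambda(t)=6-\frac{\log(1+t/T)}{\log T}-\frac{|[0,t]\cap\cI|}{M}\in[1,6],\\
\Phi(t,\zeta)=\lambda(t)(\kappa+d)+|k|\log\rho+t\Big(\frac{\mathbf 1_{k\ne0}}{T}+\frac{\nu P}{4}\min(|\eta|,P)\Big).
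\end{gather*}
Each term is subadditive in $\zeta$. Thus $\Psi:=\Phi_1+\Phi_2-\Phi$ satisfies
\begin{equation}\label{eq:subadd}
\Psi\ge0,\qquad\text{and}\qquad \Psi\ge2\min(|k_1|,|k_2|)\log\rho+t/T\quad\text{if }k_1k_2<0.
\end{equation}
Moreover, for $s\le t$,
\begin{equation}\label{eq:D}
\exp\Big(\Phi(t)-\Phi(s)-\nu\int_s^t|\xi|^2\Big)\lesssim D(t):=\exp\Big(-\kappa\big(\lambda(s)-\lambda(t)\big)-\frac\nu2\int_s^t\theta^2\Big).
\end{equation}
To see this, we must absorb the growth of the last term of $\Phi$. If $k\ne0$, it grows at rate at most $2/T$, and we use \eqref{eq:ED}. If $k=0$ and $|\eta|\ge P/2$, its rate is at most $\nu\eta^2/2$. If $k=0$ and $|\eta|<P/2$, then $d=|\eta|$, and we use $\nu P\le T^{-2}\le-\dot\lambda$.

The second weight records the growth that a wave still has ahead of it, or can confer on another wave. Set
\[
\mu=\begin{cases}1+(t_c-t)_+,&k\ne0,\\ 1+|\eta|,&k=0,\end{cases}
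\qquad \bar m=1+\frac T\kappa,\qquad m=\min(\mu,\bar m),
\]
and
\begin{equation}\label{eq:modenorm}
|a|_{t,\zeta}=\e^{\Phi}\big(m|a|+\mathbf 1_{k=0}\,\bar m|a'|\big)\le2\e^\Phi\bar m|a|.
\end{equation}
A Kelvin wave starting at $s$ is \emph{normalized} if $|a(s)|_{s,\zeta}=1$. For such a wave we write
\[
\alpha(t)=\e^{\Phi}m|a|,\qquad \beta(t)=\e^\Phi m|a^y|,\qquad \Gamma=\min(\kappa,T^{1/2}).
\]

\begin{lemma}\label{lem:waves}
Let $T\le H\le T_1$ and $\Lambda=(H/T)\log T$. A normalized Kelvin wave starting at $s$ satisfies, on $[s,H]$,
\begin{gather}
\alpha\lesssim\Lambda^3\Gamma D^{1/2},\qquad |\theta|\alpha\lesssim\Lambda^3(T+|\theta|)D^{1/2},\qquad \beta\lesssim\Lambda^3,\qquad \int_s^H\beta\lesssim\Lambda^3\Gamma,\label{eq:ab}\\
\int_s^H\kappa D^{1/2}\lesssim\Lambda T,\qquad \int_{[s,H]\cap\cI}\kappa D^{1/2}\lesssim M,\qquad \int_s^H\theta^2D\lesssim T^3.\label{eq:Dint}
\end{gather}
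If $k=0$, then also $\e^\Phi\bar m|a'|\lesssim1$.
\end{lemma}

\begin{proof}
We have $-\dot\lambda\ge1/(2\Lambda T)$ on $[0,H]$ and $-\dot\lambda\ge1/M$ on $\cI$. Together with the definition of $D$, this gives \eqref{eq:Dint}. With $w=\kappa(t-s)/T$ it also gives $D\le\e^{-w/(2\Lambda)}$, so that
\begin{equation}\label{eq:absorb}
(1+w)^jD^{1/2}\lesssim\Lambda^j,\qquad j=1,2.
\end{equation}

Suppose $k\ne0$. Since $|\xi|^2/k^2=(r/k)^2+(t_c-t)^2$ and $r\ge|k|$, we have $|\xi(s)|/|\xi(t)|\le\sqrt2\,\mu(s)/\mu(t)$. The ratio $\mu/m=\max(1,\mu/\bar m)$ is at least $1$, and it decreases by at most $(t-s)/\bar m\le w$ between $s$ and $t$. Therefore
\[
\frac{|\xi(s)|}{|\xi(t)|}\le\sqrt2\,(1+w)\frac{m(s)}{m(t)}.
\]
We insert this in \eqref{eq:inviscid}, and use \eqref{eq:D} and the fact that $m$ is nonincreasing in time. The result is
\[
\beta\lesssim(1+w)\frac{r}{|\xi|}D,\qquad \alpha\lesssim(1+w)(1+G)D,\qquad G(t):=\int_s^t\frac{r}{|\xi|}.
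\]
Now $\int_s^t|k|/|\xi|\lesssim\log T$, and $|\theta(t)|\le|\xi(t')|+|k|(t-s)$ for $s\le t'\le t$. Hence
\[
G\lesssim\min(\kappa\log T,\,t-s)\le(\log T+w)\Gamma,\qquad |\theta|G\lesssim\kappa(t-s)\log T=Tw\log T.
\]
With \eqref{eq:absorb} we get the first three bounds in \eqref{eq:ab}. The fourth follows from $\int\beta\lesssim\Lambda\min(\kappa\log T,\Lambda T/\kappa)$.

Suppose $k=0$. Then $a_0'$ is constant, which proves the last claim of the lemma. Incompressibility gives $(1+|\eta|)|a^y|\le\kappa|a'|$, so $m|a^y|\le\min(\bar m,\kappa)|a'|\le2\Gamma|a'|$. From $a_0(t)=a(s)-(t-s)a^y(s)e_x$ we obtain
\[
\beta\lesssim\min(1,\Gamma/\bar m)D,\qquad \alpha\lesssim(1+w\Gamma)D,\qquad |\theta|\alpha\lesssim(|\theta|+Tw)D.
\]
Again \eqref{eq:ab} follows from \eqref{eq:absorb} and \eqref{eq:Dint}.
\end{proof}

We measure a field by the total weight of the Kelvin waves that appear in its Duhamel formula.

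\begin{definition}
Let $f$ be a real field on $[0,T_1]$ whose modes solve \eqref{eq:ode} with some forcing $n$. We set
\[
[f](\zeta)=\kappa\Big(|\hat f(0,\zeta)|_{0,\zeta}+\int_0^{T_1}|\PP_\xi n(t,\zeta)|_{t,\zeta}\,\dd t\Big),\qquad
\|f\|_\cX=\|[f]\|_{L^1_\zeta}+\|[f]\|_{L^2_\zeta}.
\]
The fields of finite norm form a Banach space $\cX$.
\end{definition}

Each mode $\hat f(\cdot,\zeta)$ is a superposition of normalized Kelvin waves, with total mass $[f](\zeta)/\kappa$. Lemma \ref{lem:waves} with $H=T_1$ therefore gives, for all $t\le T_1$,
\begin{equation}\label{eq:pointwise}
\e^{\Phi}|\hat f|\lesssim K^{73}\,[f],\qquad\text{and}\qquad \e^\Phi|\hat f'|\lesssim T^{-1}[f]\quad\text{if }k=0.
\end{equation}
In particular, elements of $\cX$ are bounded in every $H^j$. Since $T\in P\Z$, we have $\kappa+d\lesssim1$ on the support of the data, and so
\begin{equation}\label{eq:AB}
\|u_A\|_\cX\lesssim\rho KT^{-2},\qquad \|u_B\|_\cX\lesssim\rho^2KT^{-2}.
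\end{equation}

\subsection{Structure of the nonlinearity}\label{ssec:struct}
Let $\cB(f,g)$ be the solution of the linearized equation with zero initial value and forcing $-(f\cdot\nabla)g$. By superposition,
\begin{equation}\label{eq:kernel}
[\cB(f,g)](\zeta)\le\int\cK(\zeta_1,\zeta_2)\,[f](\zeta_1)\,[g](\zeta_2)\,\dd\zeta_1,
\end{equation}
where
\begin{equation}\label{eq:K}
\cK(\zeta_1,\zeta_2)=\sup\int_0^{T_1}\frac{\kappa}{\kappa_1\kappa_2}\,\big|(\xi_2\cdot a_1)\,\PP_\xi a_2\big|_{t,\zeta}\,\dd t.
\end{equation}
The supremum is over all normalized Kelvin waves $a_1,a_2$ with frequencies $\zeta_1,\zeta_2$ and arbitrary starting times. By Young's inequality, a bound for $\cK$ on a set of pairs $(\zeta_1,\zeta_2)$ is a bound on $\cX\times\cX$ for the corresponding part of $\cB$.

\begin{proposition}\label{prop:K}
The kernel has the following properties.
\begin{enumerate}
\item For all pairs, $\cK\le\LL\rho^{-2}T^2$.
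\item If $k_1k_2\ge0$ or $\min(|k_1|,|k_2|)\ge2$, then $\cK\le\LL\rho^{-4}T^2$.
\item Suppose that $k_1k_2<0$, that one frequency lies in the support of $\hat u_B$, and that the other has $|k|=1$ and critical time at least $2T-M$. Then $\cK\le\LL\rho^{-2}TM$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa_-\le\kappa_+$ be the numbers $\kappa_1,\kappa_2$ in increasing order, and note that $\kappa\le\kappa_1+\kappa_2$. Let $Y(t)$ be the integrand in \eqref{eq:K}. We have
\[
\e^{\Phi_1+\Phi_2}m_1m_2|\xi_2\cdot a_1||a_2|\le Z(t):=(\kappa_2\alpha_1+|\theta_2|\beta_1)\alpha_2.
\]

\emph{Step 1: the basic integral.} With $H$ and $\Lambda$ as in Lemma \ref{lem:waves}, we claim that
\begin{equation}\label{eq:Z}
\int_0^HZ\lesssim\Lambda^7\Gamma_1\Gamma_2T.
\end{equation}
For the term $\kappa_2\alpha_1\alpha_2$ this is immediate from \eqref{eq:ab} and \eqref{eq:Dint}. The other term contributes at most $C\Lambda^3\int\beta_1(T+|\theta_2|)D_2^{1/2}$. Since $|\theta_2|\le\kappa_2H$, this is $O(\Lambda^7\Gamma_1\kappa_2T)$. By the Cauchy--Schwarz inequality it is also $O(\Lambda^6\Gamma_1T^{3/2})$. The smaller of the two bounds gives \eqref{eq:Z}. For $H=T_1$ we have $\Lambda^7\le K^{169}$.

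\emph{Step 2: comparison of the weights.} By \eqref{eq:modenorm}, we always have
\begin{equation}\label{eq:Y1}
Y\le\e^{-\Psi}\,\frac{2(\kappa+T)}{\kappa_1\kappa_2}Z\lesssim\e^{-\Psi}\frac{T}{\Gamma_1\Gamma_2}Z.
\end{equation}
There is a better bound when the interaction does not increase $\mu$:
\begin{equation}\label{eq:Y2}
Y\le\e^{-\Psi}\frac{6}{\kappa_-}Z\lesssim\e^{-\Psi}\frac{T^{1/2}}{\Gamma_1\Gamma_2}Z\qquad\text{if }k\ne0\text{ and }\mu\le3\mu_1\mu_2.
\end{equation}
For this it suffices to check that $\kappa m\le6\kappa_+m_1m_2$. That is clear if $m_1=\mu_1$ and $m_2=\mu_2$. Otherwise $m_j=\bar m_j$ for some $j$, and then $\kappa m\le\kappa+T\le2\kappa_+\bar m_j$.

\emph{Step 3: the case $k_1k_2\ge0$.} If $k_1k_2>0$, the critical time of $\zeta$ is a convex combination of those of $\zeta_1$ and $\zeta_2$. If $k_1\ne0=k_2$, it differs from that of $\zeta_1$ by at most $|\eta_2|$, and symmetrically if $k_1=0\neq k_2$. In these cases $\mu\le\mu_1\mu_2$, so \eqref{eq:Z} and \eqref{eq:Y2} give $\cK\lesssim K^{169}T^{3/2}$.

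If $k_1=k_2=0$, then $|\xi_2\cdot a_1|\le|\xi_2||a_1'|$, and $|\xi_2|/m_2\lesssim\kappa_2\min(\kappa_2,T)$ because $|\eta_2|\le T\kappa_2$. The last claim of Lemma \ref{lem:waves} gives
\[
Y\lesssim\frac{\kappa+T}{\kappa_1+T}\min(\kappa_2,T)\,\alpha_2\le\Big(1+\frac{\kappa_2}{T}\Big)\min(\kappa_2,T)\,\alpha_2\le2\kappa_2\alpha_2.
\]
Again $\cK\lesssim K^{169}T^{3/2}$. By \eqref{eq:room}, (1) and (2) hold whenever $k_1k_2\ge0$.

\emph{Step 4: the case $k_1k_2<0$.} We use \eqref{eq:Y1} and \eqref{eq:subadd}. On $[0,T\log^2T]$, estimate \eqref{eq:Z} holds with $\Lambda=\log^3T$. At later times $K^{169}\e^{-t/T}\le1$. Hence $\cK\le\LL\rho^{-2\min(|k_1|,|k_2|)}T^2$, which completes the proof of (1) and (2).

\emph{Step 5: proof of (3).} Let $t_B$ and $\mu_B$ be the critical time and the weight of the mode of $u_B$, and let $t_*$ be the critical time of the other mode. The output has $|k|=1$ and critical time
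\begin{equation}\label{eq:reflect}
t_c=2t_B-t_*,\qquad |2t_B-4T|\le M.
\end{equation}
Thus $t_c\le2T+2M$. It follows that $\mu=1$ to the right of $\cI$, and that $\mu\le3\mu_B$ to the left of $\cI$. If $t_*\ge2T+3M$, then also $\mu=1$ on $\cI$. At all these times \eqref{eq:Y2} applies, and their contribution is $O(\rho^{-2}K^{169}T^{3/2})=O(\rho^{-2}TM)$.

It remains to consider $t\in\cI$ when $t_*<2T+3M$. There $|\theta_1|,|\theta_2|\le5M$. Lemma \ref{lem:waves} with $H=3T$ gives $\int_\cI Z\le\LL\Gamma_1\Gamma_2M$, and we conclude by \eqref{eq:Y1} and \eqref{eq:subadd}.
\end{proof}

\subsection{Construction of the solution}\label{ssec:fixed}
We split the interaction with $u_B$ as
\[
\cB(u_B,g)+\cB(g,u_B)=\cE g+\cR g.
\]
The \emph{echo operator} $\cE$ collects the interactions in which the mode of $g$ has $k=\mp1$ and critical time less than $2T-M$, while the mode of $u_B$ has $k=\pm2$. By \eqref{eq:reflect}, every mode of $\cE g$ has critical time larger than $2T$. Therefore
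\begin{equation}\label{eq:nil}
\cE^2=0,\qquad (1-\cE)^{-1}=1+\cE.
\end{equation}
Every interaction in $\cR$ falls under (2) or (3) of Proposition \ref{prop:K}. With \eqref{eq:param} and \eqref{eq:AB}, we obtain the operator bounds on $\cX$
\begin{equation}\label{eq:ops}
\|\cE\|\le\LL K,\qquad \|\cR\|\le\LL K^{-7},\qquad \|\cB\|\le\LL K^{-18}T^2.
\end{equation}
Define the echo $u_C=\cE u_A$, and put $v=u_A+u_C$. Then
\begin{equation}\label{eq:v}
\|v\|_\cX\le\LL K^{11}T^{-2},\qquad \|\cB(u_B,u_B)\|_\cX\le\LL K^2T^{-2},
\end{equation}
where the second bound uses Proposition \ref{prop:K}(2).

\begin{proposition}\label{prop:exist}
The solution of \eqref{eq:pert} with datum \eqref{eq:data} is smooth on $[0,T_1]$, and
\[
u=u_A+u_B+u_C+g,\qquad \|g\|_\cX\le K^6T^{-2}.
\]
\end{proposition}

\begin{proof}
The equation reads $u=u_A+u_B+\cB(u,u)$. By \eqref{eq:nil}, it is equivalent to
\[
g=(1+\cE)\big[\cB(u_B,u_B)+\cR(v+g)+\cB(v+g,v+g)\big].
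\]
Consider the ball $\|g\|_\cX\le K^6T^{-2}$. By \eqref{eq:ops} and \eqref{eq:v}, on this ball the right-hand side has norm at most $\LL K^5T^{-2}$ and Lipschitz constant at most $\LL K^{-6}$. It therefore has a fixed point. The resulting solution is bounded in every $H^j$ by \eqref{eq:pointwise}, and such solutions are unique.
\end{proof}

\subsection{The rolls and the proof of Theorem \ref{thm:rolls}}\label{ssec:rolls}
It remains to show that the echo does not vanish and to compute the rolls that it creates. We use the rescaled time $\tau=t/T$. All limits below are taken as $\nu\to0$, and they are uniform in the vertical frequencies over the stated ranges.

\begin{lemma}\label{lem:pulse}
Fix $k\ne0$, $l$ and $\tau_c>0$, and let $|t_c-\tau_cT|\le2M$. Let $a$ solve \eqref{eq:ode} on $[0,\infty)$ with
\begin{equation}\label{eq:pulsehyp}
\varpi(0)=0,\qquad |q(0)|+\int_0^\infty\e^{t/T}(T+t)|n|\,\dd t\lesssim1.
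\end{equation}
Then $|q|+|a|\lesssim\e^{-t/T}$. Suppose also that $q(t_c+t')\to q_*$ for each fixed $t'\in\R$, and set
\[
h=\frac{\pi q_*}{|k|r},\qquad \bs=-\frac l{r^2}(l,0,-k).
\]
Then the measure $a^y\dd t$ has bounded total variation, and in the variable $\tau$ it converges to $h$ times the Dirac mass at $\tau_c$. Moreover, locally uniformly for $\tau\ne\tau_c$,
\begin{equation}\label{eq:pulse}
Ta^y(T\tau)\to0,\qquad a(T\tau)\to h\,\mathbf 1_{\tau>\tau_c}\,\e^{-k^2(\tau-\tau_c)^3/3}\,\bs.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:ED}, $\exp(-\nu\int_s^t|\xi|^2)\lesssim\e^{-(t-s)/T}$. The function $|\xi|^{-2}=(r^2+k^2(t-t_c)^2)^{-1}$ has integral $\pi/(|k|r)$ over $\R$. So \eqref{eq:qw} gives $|q|+|\varpi|\lesssim\e^{-t/T}$, and dominated convergence gives the claims on $a^y=q/|\xi|^2$. In the equation for $\varpi$, the terms containing $n$ contribute $O(1/T)$. Hence $\varpi(T\tau)\to-lh\,\mathbf 1_{\tau>\tau_c}\e^{-k^2(\tau-\tau_c)^3/3}$, and \eqref{eq:recover} gives the claims on $a$.
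\end{proof}

We call such a solution a \emph{pulse} of strength $h$. After division by the value of $q(0)$ in \eqref{eq:data}, the modes of $u_A$ and $u_B$ are pulses with $\tau_c=1$ and $\tau_c=2$ respectively. Their strengths are positive, since $q_*=\e^{-k^2\tau_c^3/3}$.

\begin{lemma}\label{lem:echo}
Up to complex conjugation, $u_C$ consists of the modes $k=1$, $l\in\{2,4\}$, and
\begin{equation}\label{eq:uC}
\hat u_C(t,\zeta)=K^2T^{-2}\int\varphi(\eta_1+T)\,\varphi(\eta_2-4T)\,a(t;\eta_1,\eta_2)\,\dd\eta_1.
\end{equation}
Here $a$ is a pulse with $\tau_c=3$, whose strength $h_{C,l}\in i\R\setminus\{0\}$ depends only on $l$.
\end{lemma}

\begin{proof}
Let $a_1$ be the pulse of $u_A$ with $k_1=-1$, $l_1=\pm1$, and let $a_2$ be the pulse of $u_B$ with $k_2=2$, $l_2=3$. Then \eqref{eq:uC} holds, where $a$ solves \eqref{eq:ode} with $a(0)=0$ and
\[
n=-iT^{-2}\big[(\xi\cdot a_1)a_2+(\xi\cdot a_2)a_1\big],\qquad \xi\cdot a_j=\bk\cdot a_j+\theta a_j^y.
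\]
We have $|a_j|\lesssim\e^{-t/T}$, $|a_j^y|\lesssim\e^{-t/T}|\xi_j|^{-2}$ and $|\theta|\lesssim T+t$. This gives \eqref{eq:pulsehyp}.

In the equation for $q$, the term $r^2n^y$ contributes $O(1/T)$. The other term is
\[
-\theta\,\bk\cdot n=\frac{i\theta}{T^2}\Big[2(\bk\cdot a_1)(\bk\cdot a_2)+\theta a_2^y\,(\bk\cdot a_1)+\theta a_1^y\,(\bk\cdot a_2)\Big],
\]
and $\theta/T\to3-\tau$. The last summand contributes $o(1)$, because $a_1^y\dd t$ concentrates at $\tau=1$, where $a_2\to0$. By Lemma \ref{lem:pulse}, $q(t_c+t')$ therefore converges to
\[
q_*=ih_1h_2\,(\bk\cdot\bs_1)\Big[2(\bk\cdot\bs_2)\int_2^3(3-\tau)E(\tau)\,\dd\tau+E(2)\Big],
\]
where $E(\tau)=\exp\big(-\frac13[(\tau-1)^3+4(\tau-2)^3+(3-\tau)^3]\big)$. Finally, $\bk=(1,0,3+l_1)$, so that
\[
\bk\cdot\bs_1=-\tfrac12l_1(3+2l_1)\ne0,\qquad \bk\cdot\bs_2=\tfrac3{13}(3+2l_1)>0.
\]
Both terms in the bracket are positive, and hence $q_*\in i\R\setminus\{0\}$.
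\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rolls}]
Call a frequency \emph{low} if $k=0$ and $|\eta|\le P/2$. Let $(S_0,\nu V_0)$ be the part of $u(T_1)$ with low frequencies, and let $f_0$ be the rest. By \eqref{eq:pointwise} and Proposition \ref{prop:exist},
\[
\|\e^{\Phi(T_1)}\hat u(T_1)\|_{L^2_\zeta}\lesssim K^{92}T^{-2}\to0.
\]
At low frequencies $\Phi\ge|l|+|\eta|$, which proves the claim on $S_0$. At all other frequencies $\Phi(T_1)\ge\kappa+\frac18\log^2T$, because $\nu P^2T_1=\log^2T$. Since $|\xi|\le2T_1\kappa$, this proves the claim on $f_0$.

We turn to $V_0$. The low modes of $u$ are those of $\cB(u,u)$. Let $\tilde u=u_A+u_B+u_C$. Since $\cE g$ has no mode with $k=0$, the low modes of $\cB(u,u)-\cB(\tilde u,\tilde u)$ are those of
\[
\cR g+\cB(v,g)+\cB(g,v)+\cB(g,g).
\]
This field has norm at most $\LL K^{-1}T^{-2}$ in $\cX$. By the second bound in \eqref{eq:pointwise}, its contribution to $V_0$ is $O(\LL/K)$ in each $H^j$.

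In $\cB(\tilde u,\tilde u)$, the products of $u_A$ with $u_C$ that have $k=0$ also have $|\eta|\ge2T-3M$, so they are not low. Thus only the interaction of each packet with itself matters. There $\eta$ lies within $4$ of $P\Z$, so a low frequency has $|\eta|\le4$, and $l\in\{0,\pm2\}$.

Let $a_1,a_2$ be two pulses with $k_1=-k_2>0$ that produce such a frequency. Counting both orders, their contribution to $\hat u'(T_1)$ is
\begin{multline}\label{eq:stress}
-i\int_0^{T_1}\e^{-\nu|\xi|^2(T_1-t)}\Big(\PP_\xi\big[(\xi\cdot a_1)a_2+(\xi\cdot a_2)a_1\big]\Big)'\dd t\\
=T\Big(-2il\,h_1h_2\,\bs_1^z\bs_2^z\int_0^\infty\e^{-2k_1^2\tau^3/3}\dd\tau\ (\PP_\xi e_z)'+o(1)\Big).
\end{multline}
Here we used Lemma \ref{lem:pulse}, the limits $\nu T_1\to0$ and $T_1/T\to\infty$, and the fact that every term containing some $a_j^y$ integrates to $O(1)$.

Counting solutions of $j_1+j_2=0$ and of $j_1+j_2+j_3+j_4=0$ in \eqref{eq:phi} gives, on $|\eta|\le P/2$,
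\[
\varphi^{*2}=\big(\tfrac12+o(1)\big)K^{-4}\chi^{*2},\qquad \varphi^{*4}=\big(\tfrac13+o(1)\big)K^{-4}\chi^{*4}.
\]
Since $\varphi\ge0$, the uniform errors in \eqref{eq:stress} can be integrated against these convolutions. The packets $u_A$ and $u_B$ contribute $O(K^2T^{-3}\varphi^{*2})=O(\nu K^{-2})$. The packet $u_C$ contributes \eqref{eq:stress} multiplied by $K^4T^{-4}\varphi^{*4}$. For $l=0$ this is $o(\nu)$. For $l=2$ it comes from the single pair $l_1=4$, $l_2=-2$.

Hence $V_0\to V_*$ in every $H^j$, where $V_*$ is the real field with modes $l=\pm2$ and
\[
\hat V_*(\eta,2)=-\frac{4i}{3}\,\Sigma\,\chi^{*4}(\eta)\,\frac{(-2\eta,\eta^2)}{\eta^2+4},\qquad
\Sigma=\frac{8}{85}\,h_{C,4}\overline{h_{C,2}}\int_0^\infty\e^{-2\tau^3/3}\dd\tau.
\]
By Lemma \ref{lem:echo}, $\Sigma\ne0$. Thus $V_*^y\ne0$.
\end{proof}

\section{The transition threshold in the energy norm}\label{sec:streak}
We now continue the solution from time $T_1$. Theorem \ref{thm:main} follows from Theorem \ref{thm:rolls} and the next statement, with $t_\nu=T_1+\tau_0/\nu$.

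\begin{theorem}\label{thm:streak}
Let $V_*\in H^\infty(\R\times\T)$ be divergence free with $V_*^y\ne0$. There are $\tau_0\in(0,1]$ and a nonzero $S_*\in H^3$ with the following property. If the data $u(0)=(S_0,\nu V_0)+f_0$ satisfy \eqref{eq:conv}, then for small $\nu$ the solution of \eqref{eq:pert} is smooth on $[0,\tau_0/\nu]$, and $u(\tau_0/\nu)\to(S_*,0,0)$ in $H^3$.
\end{theorem}

We first describe the $x$-independent solution (Section \ref{ssec:streak}), and then estimate the linearization around it (Section \ref{ssec:lin}). A continuation argument completes the proof in Section \ref{ssec:boot}.

\subsection*{Notation conventions for Section \ref{sec:streak}}
From now on $\tau=\nu t$ is the viscous time, $\|\cdot\|$ is the $L^2$ norm, and $\nabla'=(\de_y,\de_z)$. Hats denote the ordinary Fourier transform, with variable $\xi=(k,\theta,l)$. We write $\PP_0$ for the average in $x$, $\PP_{\neq}=1-\PP_0$, and $\langle\theta\rangle=(1+\theta^2)^{1/2}$. Constants may depend on $V_*$, but not on $\nu$ or $\tau_0$.

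\subsection{The streak}\label{ssec:streak}
The field $\bar u(t)=(S(\nu t),\nu V(\nu t))$, with $S$ and $V$ independent of $x$, solves \eqref{eq:pert} provided that
\begin{equation}\label{eq:slow}
\begin{cases}
\de_\tau V+(V\cdot\nabla')V+\nabla'p=\Delta V,\qquad \nabla'\cdot V=0,\\
\de_\tau S+V\cdot\nabla'S+V^y=\Delta S.
\end{cases}
\end{equation}
This system does not contain $\nu$. We solve it with data $(S_0,V_0)$. The standard energy estimates give $\tau_1>0$ such that, for $\tau\le\tau_1$ and small $\nu$,
\begin{equation}\label{eq:slowbounds}
\|V(\tau)\|_{H^{14}}\le C,\qquad \|S(\tau)\|_{H^{13}}\le C\tau+o(1).
\end{equation}
They also show that $(S,V)$ converges in $L^2$, and hence in $H^3$, to the solution $(\tilde S,\tilde V)$ with data $(0,V_*)$. From the second equation, $\|\tilde S(\tau)+\tau V_*^y\|\le C\tau^2$. Thus $S_*:=\tilde S(\tau_0)$ is nonzero for every small $\tau_0>0$.

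\subsection{Linear estimates around the streak}\label{ssec:lin}
The difference $f=u-\bar u$ solves
\begin{equation}\label{eq:f}
\begin{cases}
\big(\de_t+(y+S)\de_x+\nu V\cdot\nabla'-\nu\Delta\big)f^x+f^y+f'\cdot\nabla'S+\de_xp=N^x,\\
\big(\de_t+(y+S)\de_x+\nu V\cdot\nabla'-\nu\Delta\big)f'+\nu(f'\cdot\nabla')V+\nabla'p=N',\\
-\Delta p=2\de_x(f^y+f'\cdot\nabla'S)+2\nu\nabla'\cdot\big((f'\cdot\nabla')V\big),
\end{cases}
\end{equation}
where $N$ is the Leray projection of $-(f\cdot\nabla)f$. Given $N$, the equation for $f'$ is closed.

\begin{proposition}\label{prop:lin}
If $\tau_0$ and $\nu$ are small enough, then for $t\le\tau_0/\nu$
\begin{equation}\label{eq:lin}
\|f(t)\|_{H^{-1}}\le C\nu^{-8}\Big(\|f_0\|+\int_0^t\|N\|\Big).
\end{equation}
\end{proposition}

\begin{proof}
For the averages in $x$, energy estimates give
\[
\frac{\dd}{\dd t}\|\PP_0f'\|\le C\nu\|\PP_0f'\|+\|N\|,\qquad \frac{\dd}{\dd t}\|\PP_0f^x\|\le C\|\PP_0f'\|+\|N\|.
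\]
So $\PP_0f$ satisfies \eqref{eq:lin}, even with $\nu^{-1}$ in place of $\nu^{-8}$. Since $\de_xf^x=-\nabla'\cdot f'$, we have $\|\PP_{\neq}f\|_{H^{-1}}\le C\|\PP_{\neq}f'\|$. It remains to bound the last norm.

For $k\ne0$, introduce the Fourier multiplier
\[
\cM(k,\theta)=\exp\Big(4\operatorname{sgn}(k)\int_0^\theta b\Big),\qquad b(\theta)=\langle\theta\rangle^{-1}\langle\nu\theta\rangle^{-1}.
\]
It satisfies $C^{-1}\nu^4\le\cM\le C\nu^{-4}$ and $k\de_\theta\cM=4|k|b\cM$. The integral of $b$ over an interval of length $\ell$ is at most $2\log(1+\ell)$, and $b(\theta)\le C\langle\theta-\tilde\theta\rangle^2b(\tilde\theta)$. Hence
\begin{equation}\label{eq:temperate}
\frac{\cM(k,\theta)}{\cM(k,\tilde\theta)}\le C\langle\theta-\tilde\theta\rangle^8,\qquad
\Big|\frac{\cM(k,\theta)}{\cM(k,\tilde\theta)}-1\Big|\le C\langle\theta-\tilde\theta\rangle^{11}\,b(\theta)^{1/2}b(\tilde\theta)^{1/2}.
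\end{equation}

Put $F=\cM\PP_{\neq}f'$ and $Q=\|(|k|b)^{1/2}F\|^2$, and let $\eps=\sup_{\tau\le\tau_0}\|S\|_{H^{13}}$. Note that $\langle\theta,l\rangle^{11}\hat S$ has $L^1$ norm at most $C\eps$, and that multiplication by $S$ or $V$ does not change $k$. We apply $\cM\PP_{\neq}$ to the second equation in \eqref{eq:f} and pair it with $F$. The operator $\de_t+y\de_x-\nu\Delta$ produces
\[
\frac12\frac{\dd}{\dd t}\|F\|^2+4Q+\nu\|\nabla F\|^2.
\]
We estimate the other terms by \eqref{eq:temperate} and Young's inequality.

Since $S\de_x$ is antisymmetric, transport by the streak contributes only a commutator:
\[
\big|\langle[\cM,S]\de_x\PP_{\neq}f',F\rangle\big|\le C\eps Q.
\]
The terms containing $V$, including the one in the pressure, are bounded by $C\nu\|F\|(\|F\|+\|\nabla F\|)$.

The rest of the pressure gradient is $-2\nabla'\Delta^{-1}\de_x(f^y+f'\cdot\nabla'S)$. The symbol of $\nabla'\Delta^{-1}\de_x$ is bounded by $\vartheta(\xi)=|k|/|\xi|$. For two frequencies with the same $k\neq0$, we have $\vartheta(\xi)\le(1+|\xi-\tilde\xi|)\vartheta(\tilde\xi)$. So this term contributes at most $(2+C\eps)\|\vartheta^{1/2}F\|^2$. Distinguishing $|\theta|\le1/\nu$ from $|\theta|>1/\nu$, we see that $\vartheta\le\sqrt2\,|k|b+\nu^2\theta^2$.

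Altogether,
\[
\frac12\frac{\dd}{\dd t}\|F\|^2+(4-2\sqrt2-C\eps)Q+\frac\nu2\|\nabla F\|^2\le C\nu\|F\|^2+C\nu^{-4}\|N\|\|F\|.
\]
By \eqref{eq:slowbounds}, the coefficient of $Q$ is positive if $\tau_0$ and $\nu$ are small. Gr\"onwall's inequality on an interval of length at most $1/\nu$, together with the bounds on $\cM$, gives \eqref{eq:lin}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:streak} via bootstrapping}\label{ssec:boot}
Fix $\tau_0\le\min(\tau_1,1)$ so small that $S_*\ne0$ and Proposition \ref{prop:lin} applies.

\begin{bootstrap*}
Let $\nu$ be small and $t_1\le\tau_0/\nu$. If $u$ is smooth on $[0,t_1]$ and $\|f\|_{H^3}\le\nu^{20}$ there, then $\|f\|_{H^3}\le\frac12\nu^{20}$ on $[0,t_1]$.
\end{bootstrap*}

\begin{proof}[Proof of Theorem \ref{thm:streak}]
By \eqref{eq:conv}, $\|f_0\|_{H^3}\le\nu^{40}$ for small $\nu$. Equation \eqref{eq:pert} is locally well-posed in $H^3$, and a smooth solution can be continued as long as this norm stays bounded. By continuity, the Bootstrap Step shows that $u$ is smooth on $[0,\tau_0/\nu]$ and satisfies $\|u-\bar u\|_{H^3}\le\nu^{20}$ there. By Section \ref{ssec:streak}, $\bar u(\tau_0/\nu)\to(S_*,0,0)$ in $H^3$.
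\end{proof}

\begin{proof}[Proof of the Bootstrap Step]
We have $\|N\|\le C\|f\|_{H^3}^2\le C\nu^{40}$, so Proposition \ref{prop:lin} gives $\|f\|_{H^{-1}}\le C\nu^{31}$ on $[0,t_1]$. The derivatives of $U^S+\bar u$ of orders $1$ to $4$ are uniformly bounded, and $\|f\|_{H^3}\le1$. The usual energy estimate therefore yields
\[
\frac{\dd}{\dd t}\|f\|_{H^3}^2+2\nu\|\nabla f\|_{H^3}^2\le C\|f\|_{H^3}^2\le\nu\|\nabla f\|_{H^3}^2+C'\nu^{-4}\|f\|_{H^{-1}}^2.
\]
In the last inequality we split the frequencies at $|\xi|^2=C/\nu$. Integrating over a time at most $1/\nu$ gives $\|f\|_{H^3}^2\le\nu^{80}+C\nu^{57}$, which is less than $\frac14\nu^{40}$ for small $\nu$.
\end{proof}

\end{document}
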